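\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cd}{\mathrm{CD}}
\newcommand{\rcd}{\mathrm{RCD}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\ric}{Ric}

\title[Eigenvalues and a reduced number of subsets]
{A short proof of the eigenvalue estimate by a reduced number of subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Funano showed that on Alexandrov spaces satisfying $\cd(0,\infty)$ the
Chung--Grigor'yan--Yau bound for the $k$th eigenvalue of the Laplacian
survives, up to a dimension-free factor, when fewer than $k+1$ subsets
are given. We give a short proof. Comparing the Rayleigh quotients of
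$\varphi^2$ and $|\nabla\varphi|^2$ for an eigenfunction $\varphi$, we
obtain $\lambda_{k+1}\leq 4\lambda_k$. This implies Funano's theorem and
also proves his conjecture on consecutive eigenvalues, with the optimal
constant.
\end{abstract}

\maketitle

\section{Introduction}

A space containing many large subsets that lie far apart has many small
eigenvalues of the Laplacian. In general it takes $k+1$ such subsets to
control the $k$th eigenvalue, but Funano \cite[Theorem 1.1]{F} found that
fewer are enough under nonnegative Ricci curvature. The aim of this paper
is a short proof of his theorem, in the following explicit form. We write
$d(A,B)$ for the infimum of $d(a,b)$ over $a\in A$ and $b\in B$.

\begin{thm}\label{main}
Let $(X,\mu)$ be a compact weighted Alexandrov space of finite dimension
with $\mu(X)=1$, and assume $\cd(0,\infty)$. Let $1\leq l\leq k$, and let
$A_0,\dots,A_l\subseteq X$ be Borel sets of positive measure at positive
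mutual distances. Then
\begin{align*}
 \lambda_k(X,\mu)\leq
 \frac{36\cdot 4^{k-l}}{\min_{i\neq j}d(A_i,A_j)^2}
 \Big(\max_{i\neq j}\log\frac{1}{\mu(A_i)\mu(A_j)}\Big)^2 .
\end{align*}
\end{thm}

Here $\lambda_k(X,\mu)$ is the $k$th eigenvalue of the weighted Laplacian
(Subsection \ref{weight}), and $\cd(0,\infty)$ is the synthetic form of
nonnegative Ricci curvature (Section \ref{proof}). The statement in
\cite{F} has the factor $c^{k-l+1}$ with an unspecified universal $c$, so
it follows with $c=36$. It has no content if a measure or a distance
vanishes.

For $k=l$ no curvature assumption is needed. This case is due to Gromov
and V.~Milman \cite{GM} when $k=1$, and to Chung, Grigor'yan and Yau
\cite{CGY1,CGY2} in general. For arbitrary $l<k$, the only earlier proofs
we know are those of \cite{F13}, for manifolds, and of \cite{F}. They
remove the subsets one at a time. In \cite{F} each step uses separation
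distances, L\'evy radii, Strassen's theorem, and entropy estimates along
a restricted Wasserstein geodesic.

\begin{rem}
(1) Our key step is the inequality $\lambda_{k+1}\leq4\lambda_k$ (Theorem
\ref{key}). With an unspecified universal constant in place of $4$, it is
\cite[Conjecture 4.1]{F}. The conjecture was known for $k=1$, for instance
from Liu's bound $\lambda_k\leq Ck^2\lambda_1$ \cite{Liu}, and for compact
homogeneous manifolds \cite{Li,CY}.

(2) The closest result we know is that of Tang and Zhang \cite{TZ}, who
obtain sharp ratios for low Neumann eigenvalues of Euclidean convex
domains, including $\lambda_2\leq4\lambda_1$. That case of Theorem
\ref{key} is theirs. We have not compared the two arguments, and they may
overlap.

(3) The ingredients of our proof are classical. Products of eigenfunctions
serve as test functions in \cite{Li,CY}. That $|\nabla\varphi|$ is a
subsolution of the eigenvalue equation is the usual consequence of
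Bochner's formula and Kato's inequality. Locating an eigenvalue by the
sign of a polynomial in the operator goes back to Temple \cite{Te}.

(4) As in \cite{F}, the space may have a boundary, and the eigenvalues are
then the Neumann ones.
\end{rem}

Our proof leaves the subsets alone and lowers the index of the eigenvalue
instead. Curvature enters only through standard gradient bounds for the
heat flow. On a closed manifold these can be replaced by one integration
of Bochner's formula, as we explain in Section \ref{proof}.

\section{Preliminaries}

The condition $\cd(0,\infty)$ is not used in this section.

\subsection{Weighted Alexandrov spaces}\label{weight}

Let $X$ be a compact Alexandrov space of dimension $n\geq1$ with curvature
bounded below. Let $d\mu=e^{-V}d\mathcal H^n$ be a probability measure,
where $V$ is a bounded Borel function, for example a Lipschitz one. The
following facts are standard; see \cite{KMS}, \cite{St96} and
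\cite[Section 2.2]{GKO}.

A Lipschitz function $f$ has a gradient almost everywhere, and
$|\nabla f|$ is its local Lipschitz constant. The form
\begin{align*}
 \E(f,g):=\int_X\langle\nabla f,\nabla g\rangle\,d\mu
\end{align*}
on Lipschitz functions closes to a strongly local Dirichlet form, whose
domain we denote by $W^{1,2}$. Thus the Leibniz and chain rules hold for
bounded functions in $W^{1,2}$, and $\nabla f=0$ almost everywhere on
$\{f=0\}$. The \emph{weighted Laplacian} $\Delta_\mu$ is the nonnegative
self-adjoint operator associated with $\E$. There is an orthonormal basis
$\varphi_0=1,\varphi_1,\varphi_2,\dots$ of $L^2(\mu)$ consisting of
bounded real eigenfunctions, with eigenvalues
$0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$.

Put $\widehat f(j):=\int_Xf\varphi_j\,d\mu$. A function $f\in L^2(\mu)$
lies in $W^{1,2}$ exactly when $\sum_j\lambda_j\widehat f(j)^2<\infty$.
The heat semigroup $P_t:=e^{-t\Delta_\mu}$ multiplies $\widehat f(j)$ by
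$e^{-t\lambda_j}$, and $(1-e^{-t\lambda_j})/t$ increases to $\lambda_j$ as
$t\downarrow0$. Hence for $f\in L^2(\mu)$,
\begin{align}\label{domain}
 \sup_{t>0}\int_X\frac{f-P_tf}{t}\,f\,d\mu<\infty
 \quad\Longrightarrow\quad f\in W^{1,2},
\end{align}
and for $f,g\in W^{1,2}$,
\begin{align}\label{form}
 \E(f,g)=\sum_{j}\lambda_j\widehat f(j)\widehat g(j)
 =\lim_{t\downarrow0}\int_X\frac{f-P_tf}{t}\,g\,d\mu .
\end{align}

\subsection{Chung--Grigor'yan--Yau's inequality}

Up to the constant, the next lemma is the theorem of \cite{CGY1}. For
completeness we prove it with disjointly supported test functions, an
approach taken also by Gozlan and Herry \cite{GH}.

\begin{lem}\label{cgy}
Let $l\geq1$, and let $A_0,\dots,A_l\subseteq X$ be Borel sets with
$\mu(A_i)\geq\kappa>0$ and $d(A_i,A_j)\geq\delta>0$ for $i\neq j$. Then
\begin{align*}
 \lambda_l\leq\frac{36}{\delta^2}\Big(\log\frac1\kappa\Big)^2 .
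\end{align*}
\end{lem}

\begin{proof}
Note that $\kappa\leq1/2$. Put $a:=(2/\delta)\log(1/\kappa)$ and
\begin{align*}
 f_i(x):=\max\{e^{-a\,d(x,A_i)}-\kappa,\,0\}.
\end{align*}
The sets $\{f_i>0\}=\{d(\cdot,A_i)<\delta/2\}$ are disjoint, so
$f_0,\dots,f_l$ are orthogonal both in $L^2(\mu)$ and for $\E$. We have
$|\nabla f_i|\leq a(f_i+\kappa)$. Since $f_i=1-\kappa$ on $A_i$, we also
have $\|f_i\|_2\geq(1-\kappa)\sqrt\kappa\geq\kappa/2$. Therefore
\begin{align*}
 \E(f_i,f_i)^{1/2}\leq a(\|f_i\|_2+\kappa)\leq3a\|f_i\|_2,
\end{align*}
and the min-max principle gives $\lambda_l\leq9a^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The condition $\cd(0,\infty)$ of Lott--Villani \cite{LV} and Sturm
\cite{St06} asks that any two probability measures on $X$ be joined by an
$L^2$-Wasserstein geodesic along which the entropy relative to $\mu$ is
convex. We use it only through the following known result, which for
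manifolds is due to Bakry (see \cite[Chapter 3]{BGL}).

\begin{thm}[\cite{GKO,AGS,Sa}]\label{gradient}
Let $(X,\mu)$ be as in Subsection \ref{weight} and satisfy
$\cd(0,\infty)$. For every $t>0$, the operator $P_t$ maps bounded
functions to Lipschitz functions, and
\begin{align}\label{bakry}
 |\nabla P_tf|\leq P_t|\nabla f|\quad\text{$\mu$-a.e.,
 for all $f\in W^{1,2}$.}
\end{align}
\end{thm}

The two assertions are \cite[Theorem 6.5]{AGS} and
\cite[Corollary 3.5 and Section 4]{Sa}, which hold on every
$\rcd(0,\infty)$ space, that is, on every $\cd(0,\infty)$ space with
quadratic Cheeger energy \cite[Theorem 6.1]{AGMR}. Our space belongs to
this class. Indeed, it is doubling and supports a Poincar\'e inequality,
so by \cite{Ch} its Cheeger energy is $\frac12\E(f,f)$; see
\cite[Section 2.2]{GKO}. In particular, each eigenfunction
$\varphi_j=e^{t\lambda_j}P_t\varphi_j$ is Lipschitz.

The main point of the paper is the next theorem.

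\begin{thm}\label{key}
Let $(X,\mu)$ be as in Theorem \ref{main} and let $k\geq1$. Then
$\Delta_\mu$ has an eigenvalue in the interval
$[\frac43\lambda_k,4\lambda_k]$. In particular,
\begin{align*}
 \lambda_{k+1}\leq4\lambda_k .
\end{align*}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{key} gives $\lambda_k\leq4^{k-l}\lambda_l$. Apply Lemma
\ref{cgy} with $\delta:=\min_{i\neq j}d(A_i,A_j)$ and
$\kappa:=\min_i\mu(A_i)$, and note that
$\kappa\geq\min_{i\neq j}\mu(A_i)\mu(A_j)$.
\end{proof}

Before proving Theorem \ref{key} we describe the idea on a closed weighted
manifold. Let $\Delta_\mu\varphi=\lambda\varphi$ and
$G:=|\nabla\varphi|^2$. Integration by parts shows that $\varphi^2$ has
Rayleigh quotient exactly $\frac43\lambda$. If $\ric+\hess V\geq0$, then
Bochner's formula gives
\begin{align*}
 \tfrac12\Delta_\mu G\leq\lambda G-|\hess\varphi|^2 .
\end{align*}
Multiply by $G$, integrate, and use
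$|\nabla G|^2\leq4G|\hess\varphi|^2$. The result is that $G$ has Rayleigh
quotient at most $\frac43\lambda$. On the other hand,
$G/\lambda=(1-\Delta_\mu/(2\lambda))\varphi^2$. This operator does not
enlarge the components with eigenvalue at most $4\lambda$, and it enlarges
all the others. If there were no eigenvalue in
$[\frac43\lambda,4\lambda]$, it would therefore push the Rayleigh quotient
above $\frac43\lambda$. In the proof below, \eqref{bakry} takes the place
of Bochner's formula.

\begin{proof}[Proof of Theorem \ref{key}]
Put $\lambda:=\lambda_k>0$, $\varphi:=\varphi_k$ and
$u:=|\nabla\varphi|$. Both $\varphi$ and $u$ are bounded. For
$f\in W^{1,2}$ set
\begin{align*}
 Q(f):=\E(f,f)-\frac43\lambda\int_Xf^2\,d\mu
 =\sum_{j}\Big(\lambda_j-\frac43\lambda\Big)\widehat f(j)^2 .
\end{align*}

\begin{claim}\label{claim}
We have $\varphi^2,u^2\in W^{1,2}$, $Q(\varphi^2)=0$ and $Q(u^2)\leq0$.
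\end{claim}

\begin{proof}
Let $f\in W^{1,2}$ be bounded. By the chain rule, $f^2,f^3\in W^{1,2}$ and
$\E(f^2,f^2)=4\int_Xf^2|\nabla f|^2\,d\mu=\frac43\E(f,f^3)$. Thus
\begin{align}\label{square}
 Q(f^2)=\frac43\Big(\E(f,f^3)-\lambda\int_Xf^4\,d\mu\Big).
\end{align}
This vanishes for $f=\varphi$, because $\Delta_\mu\varphi=\lambda\varphi$.

Next, \eqref{bakry} applied to $\varphi$ reads $e^{-\lambda t}u\leq P_tu$.
Hence
\begin{align*}
 \frac{u-P_tu}{t}\leq\frac{1-e^{-\lambda t}}{t}\,u\leq\lambda u .
\end{align*}
Integrating against $u$, we get $u\in W^{1,2}$ by \eqref{domain}.
Integrating against $u^3$, we get $\E(u,u^3)\leq\lambda\int_Xu^4\,d\mu$
by \eqref{form}. So $Q(u^2)\leq0$ by \eqref{square}.
\end{proof}

Let $a_j:=\int_X\varphi^2\varphi_j\,d\mu$ and
$b_j:=\int_Xu^2\varphi_j\,d\mu$. The Leibniz rule gives
\begin{align*}
 \lambda_ja_j=\E(\varphi^2,\varphi_j)
 =2\E(\varphi,\varphi\varphi_j)-2\int_Xu^2\varphi_j\,d\mu
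 =2\lambda a_j-2b_j ,
\end{align*}
that is, $b_j=(\lambda-\lambda_j/2)a_j$. By Claim \ref{claim},
\begin{align*}
 0\geq Q(u^2)-\lambda^2Q(\varphi^2)
 &=\sum_j\Big(\lambda_j-\frac43\lambda\Big)(b_j^2-\lambda^2a_j^2)\\
 &=\frac14\sum_{j\geq1}\lambda_j\Big(\lambda_j-\frac43\lambda\Big)
   (\lambda_j-4\lambda)\,a_j^2 .
\end{align*}
Suppose that no eigenvalue lies in $[\frac43\lambda,4\lambda]$. Then every
$a_j^2$ in the last sum has a positive coefficient, so $a_j=0$ for all
$j\geq1$. Since $a_0=1$, this gives $Q(\varphi^2)=-\frac43\lambda$,
contrary to Claim \ref{claim}.

Hence some $\lambda_j$ lies in $[\frac43\lambda_k,4\lambda_k]$. As
$\lambda_j>\lambda_k$, we have $j\geq k+1$, and so
$\lambda_{k+1}\leq\lambda_j\leq4\lambda_k$.
\end{proof}

\section{Conjecture}

Theorem \ref{key} proves \cite[Conjecture 4.1]{F}. The constant $4$ cannot
be lowered, since $\lambda_2=4\lambda_1$ on an interval and
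$\lambda_3=4\lambda_2$ on a circle. The theorem applies in particular to
the Neumann eigenvalues of a bounded convex domain in $\mathbb R^n$, for
which Funano had obtained $\lambda_{k+1}\leq Cn^4\lambda_k$ (see
\cite[Section 1]{F26}).

The iterated bound $\lambda_k\leq4^{k-l}\lambda_l$ is presumably wasteful
when $k-l$ is large. Known results suggest the following statement, which
we do not prove.

\begin{conj}
There is a universal constant $C$ such that
$\lambda_k\leq C(k/l)^2\lambda_l$ for every $(X,\mu)$ as in Theorem
\ref{main} and all $1\leq l\leq k$.
\end{conj}

The case $l=1$ is Liu's theorem \cite{Liu}. For convex domains in
$\mathbb R^n$ the inequality is proved in \cite{F26} with $Cn^{10}$ in
place of $C$. By Lemma \ref{cgy}, the conjecture would allow one to replace
$4^{k-l}$ in Theorem \ref{main} by $C(k/l)^2$.

\end{document}
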